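# Noise sensitivity of randomly forced discrete heat equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the discrete stochastic heat equation $u_{n+1}=\mathcal P(e^{\beta\xi_n}u_n)$ on $\mathbf Z^d$, where $\mathcal P$ is the transition operator of a random walk and the forcing $\xi$ is i.i.d. and either bounded or Gaussian. For $d=1$ and every $\beta>0$, we prove that $\log u_n(x)$ is noise sensitive: an arbitrarily small perturbation of the forcing makes it asymptotically independent of its original value. The same holds for planar last-passage percolation with Gaussian weights. The proof uses no exact formulas, no curvature assumption and no knowledge of fluctuation exponents. For $d=2$, and for $d\ge3$ under a strong-disorder condition, noise sensitivity in mean square is equivalent to divergence of the variance.

*Keywords:* directed polymers; noise sensitivity; stochastic heat equations.

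## 1. Introduction

Consider the parabolic Anderson model
$$\partial_tu=\mathcal Lu+\beta u\,\xi,\tag{1.1}$$
where $\mathcal L$ generates a Markov process and the forcing $\xi$ is white in time. Its solution tends to be intermittent, meaning that rare high peaks dominate its moments [10]. Foondun and Khoshnevisan [15] developed a theory of this phenomenon for equations that are discrete in both time and space.

Moment estimates say little about how a typical value of the solution depends on the forcing. If the forcing were additive, resampling one percent of it would leave the solution highly correlated with its former value. The same stability holds for multiplicative forcing when $d\ge3$ and $\beta$ is small, since the normalized partition function then converges [7]. In one dimension the opposite is expected: any fixed amount of resampling should eventually erase all information about $\log u$. This is *noise sensitivity* in the sense of Benjamini, Kalai and Schramm [5].

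The quantity $\log u$ is the free energy of a directed polymer, and its zero-temperature analogue is a last-passage time. For Gaussian weights, Chatterjee [11] showed that the *path* is chaotic: it has little overlap with its perturbed version. This is equivalent to sublinear variance [3, 6]. Ganguly and Hammond [17] located the onset of path chaos in Brownian last-passage percolation. Path chaos does not by itself imply that the *free energy* decorrelates.

Less is known about the free energy. Ahlberg and de la Riva [1] proved noise sensitivity for first-passage crossings with restricted vertical fluctuations, in response to a question of Benjamini. Ahlberg, Hillairet and Toropova [2] proved it for geometric last-passage percolation, which is exactly solvable. Related results for solvable continuum models appear in [16, 18]. Caravenna and Donadini [9] treat $d=2$ in the critical window, where $\beta\to0$. To our knowledge, noise sensitivity was not known at fixed coupling for any unconstrained model of this kind that is not exactly solvable. We prove it here.

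The difficulty is as follows. Hypercontractivity reduces the problem to showing that the part of the free energy that is linear in $\xi$ is negligible. But this linear part is what gives the classical lower bounds on the variance [23, 25]. We must therefore show that those bounds are never sharp, without knowing the order of either side.

We argue by contradiction. If the linear part is not negligible, then the forcing ahead of the polymer, seen from the polymer, has a square-integrable density. In the limit we obtain a stationary solution with the same property. Such a solution imposes two conditions on the fluctuations of the free energy over time $L$: they are $O(L^{0.45})$, and if unbounded they grow almost like $L^{1/2}$. So they are bounded, which is impossible in one dimension.

Several tools are borrowed. The hypercontractive reduction follows [5, 21], in a semigroup form like that of [8]. Shifting the starting point is an idea from [6]. Stationary limits of free-energy increments were constructed in [14, 19]. The interplay between superadditivity and fluctuations in Section 4 is in the spirit of [4].

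Section 2 states the results. Sections 3 and 4 contain auxiliary results and a priori estimates, and Section 5 contains the main proofs. Section 6 supplies the one estimate that is particular to last-passage percolation.

Throughout, $\|X\|_p:=\{\mathrm E|X|^p\}^{1/p}$ and $x_\pm:=\max(\pm x,0)$. Constants $c,C>0$ may change from line to line and never depend on the length of the polymer.

## 2. Main results

Let $\mathcal P=\mathcal I+\mathcal L$ be the transition operator of a random walk on $\mathbf Z^d$. We assume that the set of steps $\mathcal R:=\{z:P_{0,z}>0\}$ is finite and contains $0,e_1,\dots,e_d$. An affine change of space-time coordinates puts the simple random walk in this form. Fix $\beta>0$ and consider
$$u_{n+1}=\mathcal P(e^{\beta\xi_n}u_n),\qquad u_0\equiv1.\tag{2.1}$$
Let $\Lambda(\beta):=\ln\mathrm Ee^{\beta\xi_0(0)}$ and $\eta:=e^{\beta\xi-\Lambda(\beta)}-1$. Then $v_n:=e^{-n\Lambda(\beta)}u_n$ solves $v_{n+1}-v_n=\mathcal Lv_n+\mathcal P(v_n\eta_n)$. This is the linear equation of [15], except that the forcing acts before the smoothing.

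**Assumptions 2.1.** The variables $\xi_t(x)$ are i.i.d. with mean $0$ and variance $1$. One of the following holds, and it defines the perturbed forcing $\xi^s$ for $s>0$.

- **(B)** The variables are bounded. To get $\xi^s$, resample each of them independently with probability $1-e^{-s}$.
- **(G)** The variables are Gaussian, and $\xi^s:=e^{-s}\xi+(1-e^{-2s})^{1/2}\xi'$ with $\xi'$ an independent copy.

For a path $\pi=(\pi_r,\dots,\pi_t)$ with steps in $\mathcal R$, let
$$H(\pi):=\sum_{j=r+1}^t\{\ln P_{\pi_{j-1},\pi_j}+\beta\xi_j(\pi_j)\}.$$
Let $F_n:=\ln\sum_\pi e^{H(\pi)}$, where the sum is over $n$-step paths started at the origin at time $0$. After reversing the order of the time slices, $F_n=\ln u_n(0)$. Let $F_n'$ be the same quantity computed from $\xi^s$.

**Theorem 2.2.** *Let $d=1$. For every $\beta>0$ and $s>0$, as $n\to\infty$,*
$$\operatorname{Corr}(F_n,F_n')\to0\tag{2.2}$$
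*and*
$$\sup_{b,b'\in\mathbf R}\big|\mathrm P\{F_n>b,\,F_n'>b'\}-\mathrm P\{F_n>b\}\,\mathrm P\{F_n>b'\}\big|\to0.\tag{2.3}$$

In particular, the event that $u_n(0)$ exceeds its median is noise sensitive. The next result is the zero-temperature counterpart.

**Theorem 2.3.** *Assume (G). Let $F_n:=\max_\pi\sum_{t=1}^n\xi_t(\pi_t)$, where $\pi$ ranges over paths in $\mathbf Z$ with $\pi_0=0$ and steps in $\{0,1\}$. Then (2.2) and (2.3) hold for every $s>0$.*

For $\theta\in\mathbf R^d$, let $F_n^\theta:=\ln\sum_\pi e^{H(\pi)+\theta\cdot\pi_n}$. Define the quenched and annealed Lyapounov exponents
$$\gamma(\theta):=\lim_{n\to\infty}\tfrac1n\mathrm EF_n^\theta,\qquad\lambda(\theta):=\Lambda(\beta)+\ln\sum_zP_{0,z}e^{\theta\cdot z}.$$

**Theorem 2.4.** *Let $d\ge2$, and suppose that $\gamma(\theta)<\lambda(\theta)$ for every $\theta$. Fix $s>0$ and a sequence of values of $n$ tending to infinity. Along this sequence:*

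1. *(2.2) holds if and only if $\operatorname{Var}F_n\to\infty$;*
2. *(2.3) holds provided that $\sup_b\mathrm P\{|F_n-b|\le1\}\to0$.*

The hypothesis holds for every $\beta>0$ when $d=2$. Indeed, Junk and Lacoin [20, Section 2.3] show that the quenched exponent is strictly below the annealed one for every finite-range walk whose symmetrization is recurrent. In any dimension, the hypothesis holds if $\beta\Lambda'(\beta)-\Lambda(\beta)>\ln|\mathcal R|$, by the usual fractional-moment bound [12].

We do not prove that the variance diverges when $d\ge2$, so Theorem 2.4 is only a criterion. Our method also gives no rate. In particular, it does not reach the conjectured threshold $s\approx n^{-1/3}$ in one dimension.

## 3. Some auxiliary results

We treat the three theorems together. For a finite family of real numbers, put
$$\bigoplus_ia_i:=\max_\mu\Big\{\sum_i\mu_ia_i+\tau\operatorname{Ent}(\mu)\Big\},\tag{3.1}$$
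where $\mu$ ranges over probability vectors and $\operatorname{Ent}$ is Shannon entropy. This equals $\ln\sum e^{a_i}$ when $\tau=1$, and $\max a_i$ when $\tau=0$. The case $\tau=0$ always refers to Theorem 2.3. There we take $\beta=1$ and $P_{0,0}=P_{0,1}=\frac12$, which changes $F_n$ only by a constant.

Define
$$F_n^\theta(t,x):=\bigoplus_\pi\{H(\pi)+\theta\cdot(\pi_{t+n}-x)\},$$
over $n$-step paths started at $x$ at time $t$. We omit $(t,x)$ when it is $(0,0)$, and $\theta$ when it is $0$.

The maximizer in (3.1) is the *polymer measure*. It is a.s. unique and is a Markov chain. If $\mu_n$ is the law of its endpoint, concatenation gives
$$F^\theta_{n+k}\ge F_n^\theta+\sum_y\mu_n(y)F_k^\theta(n,y).\tag{3.2}$$
Thus $\mathrm EF_n^\theta$ is superadditive, the limit $\gamma(\theta)$ exists and is finite, and $\mathrm EF_n^\theta\le n\gamma(\theta)$.

We use two standard estimates. First, for any $N$ nonrandom paths with $j$ steps each,
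$$\big\|\max|H(\pi)|\big\|_2\le C\big(j+\sqrt{j\ln N}\big).\tag{3.3}$$
Second, let $W$ be a $1$-Lipschitz function of $F_n^\theta$, or of a finite maximum of the variables $F_n^\theta(0,x)$. Azuma's inequality under (B), and Gaussian concentration under (G), give
$$\|W-\mathrm EW\|_4\le C\sqrt n,\qquad\operatorname{Var}\mathrm E[W\mid\xi_1,\dots,\xi_I]\le CI.\tag{3.4}$$

Let $B_k:=\{0,\dots,k\}^d$. Every point of $B_k$ can be reached from $0$ in $dk$ steps.

**Lemma 3.1.** *For all $n\ge1$ and $z\in\mathcal R$, we have $\mathrm E|F_n-F_{n-1}(1,z)|+\mathrm E|F_n-F_{n-1}|\le C$.*

*Proof.* Both differences have mean $\mathrm EF_n-\mathrm EF_{n-1}$. This is bounded above, by Jensen's inequality if $\tau=1$ and by Lemma 6.1 if $\tau=0$. The first difference is at least $\ln P_{0,z}+\beta\xi_1(z)$. By (3.2), the second is at least $\sum_y\mu_{n-1}(y)F_1(n-1,y)$. Hence their negative parts have bounded means. $\square$

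### 3.1. The linear part of the free energy

Call a smooth function $\phi$ *admissible* if $\phi'$ is positive and bounded and $|\phi''|\le\phi'$. We need only increasing linear functions and the logistic functions $y\mapsto1/(1+e^{b-y})$. Constants will not depend on $\phi$.

Let $f:=\phi(F_n^\theta)$. For a site $a=(t,x)$ with $1\le t\le n$, let $\mu(a)$ be the probability that the polymer visits $a$. Put $\mu(a):=0$ for other sites. Define
$$Y_a:=\phi'(F_n^\theta)\mu(a),\qquad m(a):=\mathrm E[\xi_af],\qquad V:=\sum_am(a)^2.$$
Then $\partial f/\partial\xi_a=\beta Y_a$.

Let $\mathrm E_a$ denote integration over $\xi_a$ alone. Under (G), $\mathrm E_a[\xi_af]=\beta\mathrm E_aY_a$. Under (B), changing any one variable changes $Y_a$ by at most a fixed factor $K$. Writing $\mathrm E_a[\xi_af]$ as a covariance, we obtain in both cases
$$c\,\mathrm E_aY_a\le\mathrm E_a[\xi_af]\le C\,\mathrm E_aY_a.\tag{3.5}$$

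Let $T_sf:=\mathrm E[f(\xi^s)\mid\xi]$. These operators form a self-adjoint semigroup.

**Lemma 3.2.** *For every $s>0$ there are $C$ and $\kappa\in(0,1)$ such that $\operatorname{Var}T_{2s}f\le CV^\kappa(\operatorname{Var}f)^{1-\kappa}$.*

*Proof.* We claim that, for some $p\in(1,2)$:

- (a) $\operatorname{Var}T_{2s}f\le C\sum_a\|T_{2s}Y_a\|_2^2$;
- (b) $\|T_{2s}Y_a\|_2\le\|T_sY_a\|_p$;
- (c) $\sum_a\|T_sY_a\|_2^2\le C\operatorname{Var}f$.

Grant these and put $\kappa:=2/p-1$. Interpolation and (3.5) give $\|T_sY_a\|_p\le Cm(a)^\kappa\|T_sY_a\|_2^{1-\kappa}$. Hölder's inequality then proves the lemma.

Under (G), $\partial_aT_sf=\beta e^{-s}T_sY_a$. Thus (a) is the Poincaré inequality and (b) is Nelson's hypercontractivity. Claim (c) follows from the Hermite expansion, since $ke^{-2sk}$ is bounded in $k$.

Under (B), put $D_ag:=g-\mathrm E_ag$. This operator commutes with $T_s$. Since $|D_af|\le CY_a$, claim (a) follows from the Efron–Stein inequality. Next, $Y_a\le C\mathrm E_a[\xi_af]$ and $T_s\mathrm E_a[\xi_af]=e^s\mathrm E_a[\xi_aT_sf]$. Hence $\|T_sY_a\|_2\le C\|D_aT_sf\|_2$, and (c) follows from the Hoeffding expansion.

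For (b), let $Y$ be a positive function of one variable with mean $1$ and $\sup Y\le K\inf Y$. If $p$ is close to $2$, Taylor's formula gives
$$\|Y\|_p^2\ge\mathrm EY^p\ge1+\tfrac12p(p-1)K^{p-2}\operatorname{Var}Y\ge1+e^{-2s}\operatorname{Var}Y=\|T_sY\|_2^2.$$
The bound on ratios in each variable is preserved by averaging. So the usual tensorization by Minkowski's inequality extends this estimate to functions of several variables that satisfy that bound. Apply it to $T_sY_a$. $\square$

The next lemma is a version of the logarithmic lower bound of Newman and Piza [23].

**Lemma 3.3.** *If $d=1$, then for every $\theta$ we have $\operatorname{Var}F_n^\theta\ge c\ln n$ and $\sup_b\mathrm P\{|F_n^\theta-b|\le1\}\to0$.*

*Proof.* Let $w_a:=1/t$ if $a=(t,x)$ can be reached from the origin and $1\le t\le n$. Let $w_a:=0$ otherwise. For $n\ge2$ we have $\sum w_a^2\le C\ln n$ and $\sum w_aY_a\ge\phi'(F_n^\theta)\ln n$. By (3.5),
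$$c\ln n\cdot\mathrm E\phi'(F_n^\theta)\le\mathrm E\Big[f\sum_aw_a\xi_a\Big]\le C(\ln n\cdot\operatorname{Var}f)^{1/2}.$$
Take $\phi$ linear for the first assertion and logistic for the second. $\square$

### 3.2. A coupling

This is the sequential coupling of Marton [22] and Talagrand [24].

**Lemma 3.4.** *Let $X=(X_1,\dots,X_N)$ have i.i.d. coordinates distributed as $\xi_0(0)$, and let $\mathrm P\{X\in A\}>0$. There is a random vector $X'\in A$, coupled with $X$, such that $\zeta_i:=\mathrm E[\,|X_i-X_i'|\mid X]$ depends only on $X_1,\dots,X_i$ and*
$$\sum_i\mathrm E\zeta_i^2\le C\ln\frac1{\mathrm P\{X\in A\}}.$$

*Proof.* Let $\nu$ be the law of $X$ conditioned on $A$. Suppose the first $i-1$ pairs have been constructed. Let $\nu_i$ be the conditional law under $\nu$ of the $i$th coordinate, given $X'_1,\dots,X'_{i-1}$. Let $r$ be its density with respect to the law of $X_i$, and let $h_i$ be the corresponding relative entropy. Draw $X_i$ independently of the past and couple it with $X_i'\sim\nu_i$ as follows.

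Under (G), use the monotone coupling. Its mean squared displacement is at most $2h_i$, by Talagrand's inequality [24]. Under (B), use the maximal coupling. Given $X_i$ and the past, the two values differ with probability $(1-r(X_i))_+$. The mean square of this probability is at most $2h_i$, because $(1-r)_+^2\le2(r\ln r-r+1)$.

The later coordinates of $X$ are independent of the first $i$ pairs, so $\zeta_i$ depends only on $X_1,\dots,X_i$. Jensen's inequality gives $\mathrm E\zeta_i^2\le C\mathrm Eh_i$. By the chain rule, $\sum_i\mathrm Eh_i=-\ln\mathrm P\{X\in A\}$. $\square$

### 3.3. Stationary solutions

Let $\Omega$ be the space of triples $\omega=(\xi,G,q)$, with the product topology. Here $\{\xi_t(x)\}_{t\ge1}$ and $\{G_t(x)\}_{t\ge0}$ are real arrays with $G_0(0)=0$. For $t\ge0$, each $q_t(x,\cdot)$ is a probability vector on $\mathcal R$.

For $t\ge0$, the shift $\Theta_{t,x}$ moves the origin to $(t,x)$ and subtracts $G_t(x)$ from $G$. Given $\omega$, let $S$ be the Markov chain that starts at $S_0=0$ and steps from $x$ to $x+z$ at time $t$ with probability $q_t(x,z)$. Write $\langle\cdot\rangle$ for expectation over $S$.

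**Definition 3.5.** A *regular stationary solution* is a probability measure $Q$ on $\Omega$, together with a probability density $\rho\in L^2(Q)$, that has the following properties. Here $\mathrm E$ denotes expectation under $Q$.

- **(S1)** $Q$ is invariant under all shifts, and each $G_t(x)$ is integrable.
- **(S2)** For each $t$, the slices $\xi_1,\dots,\xi_t$ have the law in Assumptions 2.1 and are independent of $\Theta_{t,0}\omega$.
- **(S3)** Almost surely, for all $t$ and $x$,
$$G_t(x)=\bigoplus_{z\in\mathcal R}\{\ln P_{0,z}+\beta\xi_{t+1}(x+z)+G_{t+1}(x+z)\},$$
and $q_t(x,\cdot)$ attains the maximum in (3.1).
- **(S4)** $\mathrm E[\rho\langle U(\Theta_{1,S_1}\omega)\rangle]=\mathrm E[\rho U]$ for every bounded measurable $U$.

By (S4), $\Theta_{t,S_t}\omega$ has law $\rho Q$ for every $t$ when $\omega$ has law $\rho Q$.

The ergodic theorem provides the limits
$$\theta_i:=\lim_{k\to\infty}G_0(ke_i)/k,\qquad\alpha:=-\lim_{k\to\infty}G_k(0)/k.$$
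They are invariant under every shift. For instance, the law of $G_t(x+ke_i)-G_0(ke_i)$ does not depend on $k$, which shows that $\theta_i\circ\Theta_{t,x}=\theta_i$ a.s.

Conditioning on $(\theta,\alpha)$, and normalizing $\rho$, therefore preserves (S1)–(S4) and the square integrability of $\rho$, for $\rho Q$-almost every value. For (S2), note that $(\theta,\alpha)$ is a function of $\Theta_{t,0}\omega$. So if a regular stationary solution exists, then one exists with $\theta$ and $\alpha$ constant. We then say that it has *slope* $\theta$.

Fix such a solution, and put $\bar G_t(x):=G_t(x)-\theta\cdot x+\alpha t$. Applying the $L^1$ ergodic theorem along each axis gives
$$\mathrm E\bar G_t(x)=0,\qquad\mathrm E|\bar G_t(x)|=o(t+|x|).\tag{3.6}$$

Write $S^L:=(S_0,\dots,S_L)$, and let $\operatorname{Ent}(S^L)$ be its entropy given $\omega$. Define
$$R_L:=\langle H(S^L)+\theta\cdot S_L\rangle+\tau\operatorname{Ent}(S^L).$$
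The chain rule for entropy and (S3) show that
$$R_L=\Big\langle\sum_{t<L}R_1\circ\Theta_{t,S_t}\Big\rangle=\alpha L-\langle\bar G_L(S_L)\rangle.\tag{3.7}$$
Let $F_L^\theta[\xi']$ be the free energy computed from an arbitrary array $\xi'$. By (3.1),
$$R_L\le F_L^\theta[\xi']+\beta\Big\langle\sum_{t=1}^L|\xi_t(S_t)-\xi'_t(S_t)|\Big\rangle.\tag{3.8}$$

**Lemma 3.6.** *For every $L\ge1$, $\mathrm E[\rho R_L]\ge L\gamma(\theta)$.*

*Proof.* By (3.7) and (S4), $\mathrm E[\rho R_L]=L\,\mathrm E[\rho R_1]$. We show that $\mathrm E[\rho R_1]\ge\alpha\ge\gamma(\theta)$.

Iterating (S3) gives $0=\bigoplus_\pi\{H(\pi)+G_L(\pi_L)\}$. Insert the polymer measure for $F_L^\theta$ in (3.1) to get
$$0\ge F_L^\theta-\alpha L+\sum_y\mu_L(y)\bar G_L(y).$$
By (S2), $\mu_L$ is independent of the increments $\bar G_L(y)-\bar G_L(0)$. So the last sum has mean zero, by (3.6). It follows that $\alpha\ge\gamma(\theta)$.

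Fix a small $\delta>0$ and let $k:=\lfloor\delta L\rfloor$. Cover the sites that can be reached at time $L$ by translates $x_i+B_k$, where $|x_i|\le CL$ and the number of translates is bounded in terms of $\delta$. If $y\in x_i+B_k$, then (S3) gives
$$G_L(y)\le G_{L-dk}(x_i)-H(\pi)$$
for any path $\pi$ from $(L-dk,x_i)$ to $(L,y)$. Choose one such path for each $y$. By (3.3) and (3.6),
$$\mathrm E\max_y\bar G_L(y)_+\le C\delta L+o(L),$$
where $y$ ranges over the reachable sites and $C$ does not depend on $\delta$.

Hence $(\alpha-R_L/L)_+\to0$ in probability. These variables are bounded in $L^2(Q)$, by (3.3) and the definition of $R_L$. So they converge weakly to $0$ in $L^2(Q)$. Testing against $\rho$ gives $\mathrm E[\rho R_1]\ge\alpha$. $\square$

## 4. A priori estimates

Throughout this section we fix a regular stationary solution with slope $\theta$. Write
$$\gamma:=\gamma(\theta),\qquad X_L:=F_L^\theta-L\gamma,\qquad\sigma_L:=\|(X_L)_+\|_2.$$
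The law of $X_L$ is determined by the i.i.d. forcing alone.

**Proposition 4.1.** *For all $L\ge2$, $\sigma_L\le CL^{0.45}$.*

*Proof.* Let $k:=\lceil L^{1/3}\rceil$ and $\Phi:=\max_{x\in B_k}F_L^\theta(0,x)$. Every point $(0,x)$ with $x\in B_k$ can be reached from $(-dk,0)$. So (3.3) gives
$$\mathrm E\Phi\le\mathrm EF^\theta_{L+dk}+Ck\le L\gamma+Ck.\tag{4.1}$$

Let $b$ be the smallest number with $\mathrm P\{\Phi\le b\}\ge1/L$. It is at most a median of $\Phi$, so (3.4) gives $\|(b-\Phi)_+\|_2\le C\sqrt L$. Since $\mathrm P\{\Phi<b\}\le1/L$, the Cauchy–Schwarz inequality yields
$$\mathrm E(b-\Phi)_+\le C.\tag{4.2}$$

We now bound $b$ from below. Apply Lemma 3.4 to the event $\{\Phi\le b\}$, listing the finitely many relevant variables in order of *decreasing* time. We obtain variables $\zeta_t(y)\ge0$, equal to zero at the other sites. Each $\zeta_t(y)$ depends only on the slices $\xi_j$ with $j\ge t$, and
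$$\sum_{t,y}\mathrm E\zeta_t(y)^2\le C\ln L.$$

Let $\zeta^x_t(y):=\zeta_t(y-x)\circ\Theta_{0,x}$. These variables correspond to the same coupling for the box $x+B_k$. If $x\in-B_k$, that box contains the origin, so the coupled array $\xi'$ satisfies $F_L^\theta[\xi']\le b$. Averaging (3.8) over the auxiliary randomness of the coupling gives
$$R_L\le b+\beta\Big\langle\sum_{t=1}^L\zeta_t^x(S_t)\Big\rangle\qquad\text{for all }x\in-B_k.$$
Average over these $x$ and use the Cauchy–Schwarz inequality:
$$R_L\le b+\beta\Big\langle\sum_{t=1}^LU_t(S_t)\Big\rangle,\qquad U_t(y):=\Big(\frac1{|B_k|}\sum_{x\in\mathbf Z^d}\zeta_t^x(y)^2\Big)^{1/2}.\tag{4.3}$$

The field $U_t$ satisfies $U_t(y)=U_t(0)\circ\Theta_{0,y}$ and depends only on the slices with index at least $t$. Moreover,
$$\sum_t\|U_t(0)\|_2^2\le Ck^{-d}\ln L.$$
We may therefore write $\sum_{z\in\mathcal R}U_t(y+z)=\hat U_t\circ\Theta_{t-1,y}$, where $\hat U_t$ is a function on $\Omega$ with $\|\hat U_t\|_2\le|\mathcal R|\,\|U_t(0)\|_2$. Since $S_t-S_{t-1}\in\mathcal R$, property (S4) gives
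$$\mathrm E[\rho\langle U_t(S_t)\rangle]\le\mathrm E[\rho\hat U_t]\le|\mathcal R|\,\|\rho\|_2\,\|U_t(0)\|_2.$$
Combining this with (4.3) and Lemma 3.6, we find that
$$L\gamma\le b+C(k^{-d}L\ln L)^{1/2}\le b+CL^{1/3}\sqrt{\ln L}.$$

Together with (4.2), this gives $\mathrm E(\Phi-L\gamma)_-\le CL^{1/3}\sqrt{\ln L}$. By (4.1), the positive part obeys the same bound. Since $F_L^\theta\le\Phi$,
$$\|(X_L)_+\|_1\le CL^{1/3}\sqrt{\ln L}.$$
Also $\|(X_L)_+\|_4\le C\sqrt L$, by (3.4) and $\mathrm EX_L\le0$. Interpolation gives $\sigma_L\le CL^{4/9}(\ln L)^{1/6}$, and $4/9<0.45$. $\square$

The next estimate says that $X_L$ cannot lie far below zero on the scale $\sigma_L$.

**Proposition 4.2.** *For every $\varepsilon>0$ there is $C_\varepsilon<\infty$ such that, for all $L\ge1$ and $K>0$,*
$$\mathrm E\max(X_L,-K)\ge-C_\varepsilon-\varepsilon(K+\sigma_L).$$

*Proof.* Let $W:=\max(X_L,-K)$. By (3.8) with $\xi'=\xi$ and Lemma 3.6, $\mathrm E[\rho W]\ge\mathrm E[\rho X_L]\ge0$.

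Put $\rho_I:=\mathrm E[\rho\mid\xi_1,\dots,\xi_I]$ and $\rho_\infty:=\mathrm E[\rho\mid\xi]$. Choose $I$ with $\|\rho_\infty-\rho_I\|_2\le\varepsilon$. Since $W$ is a function of $\xi$, (3.4) gives
$$\mathrm E[\rho W]-\mathrm EW=\operatorname{Cov}(\rho_I,W)+\operatorname{Cov}(\rho_\infty-\rho_I,W)\le C\|\rho\|_2\sqrt I+\varepsilon\|W\|_2.$$
Finally, $\|W\|_2\le K+\sigma_L$. $\square$

**Proposition 4.3.** *The sequence $\{X_L\}$ is tight.*

*Proof.* We proceed in three steps.

*Step 1: concatenation.* Put $y_0:=0$. Recursively, sample $y_j$ from the endpoint law of the polymer that defines $A_j:=F_L^\theta((j-1)L,y_{j-1})$. Then $A_1,\dots,A_k$ are independent copies of $F_L^\theta$.

If $\tau=0$, then $\sum A_j\le F^\theta_{kL}$. If $\tau=1$, summing over the $y_j$ gives $\mathrm E[e^{\sum A_j}\mid\xi]=e^{F^\theta_{kL}}$. In both cases $\mathrm E\exp(\sum A_j-F_{kL}^\theta)\le1$. Consequently,
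$$\Big\|\Big(\sum_{j=1}^k(A_j-L\gamma)\Big)_+\Big\|_2\le\sigma_{kL}+2.\tag{4.4}$$

*Step 2: $\sigma_L$ is bounded.* Suppose instead that $\sigma_{M_i}\to\infty$ for some sequence $M_i$. By Proposition 4.1, $\sigma_L/L^{0.46}$ attains its maximum over $L\ge M_i$ at some $L_i$. Then
$$\sigma_{L_i}\to\infty,\qquad\sigma_{kL_i}\le k^{0.46}\sigma_{L_i}\quad\text{for all }k\ge1.$$

Let $Z^i:=X_{L_i}/\sigma_{L_i}$, so that $\|Z^i_+\|_2=1$. Proposition 4.2 gives
$$\liminf_{i\to\infty}\mathrm E\max(Z^i,-K)\ge0\qquad\text{for every }K>0.$$
Hence $\{Z^i\}$ is tight. Pass to a subsequence that converges in law to $Z$. The positive parts are uniformly integrable, so $\mathrm EZ_+\le1$ and $\mathrm E\max(Z,-K)\ge0$ for all $K$. Thus $Z$ is integrable and $\mathrm EZ\ge0$.

Let subscripts denote independent copies. By (4.4),
$$\limsup_{i\to\infty}\big\|(Z^i_1+\dots+Z_k^i)_+\big\|_2\le k^{0.46}\qquad\text{for every }k.\tag{4.5}$$

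Suppose that $Z=0$ a.s. For $\delta\in(0,1)$,
$$(Z_1^i+Z_2^i)_+^2\ge(Z_1^i-\delta)_+^2\mathbf 1_{\{|Z_2^i|\le\delta\}}+(Z_2^i-\delta)_+^2\mathbf 1_{\{|Z_1^i|\le\delta\}}.$$
The mean of the right side is at least $2(1-\delta)^2-o(1)$. For small $\delta$, this contradicts (4.5) with $k=2$.

Otherwise, $\mathrm E(Z_1+\dots+Z_k)_+\ge c\sqrt k$. This follows from Jensen's inequality if $\mathrm EZ>0$, and from the Marcinkiewicz–Zygmund inequality if $\mathrm EZ=0$. By Fatou's lemma, it contradicts (4.5) for large $k$.

*Step 3: tightness.* Step 2 controls the upper tail. Proposition 4.2 gives
$$K\,\mathrm P\{X_L\le-K\}\le\sigma_L+C_\varepsilon+\varepsilon(K+\sigma_L).$$
Divide by $K$, take the supremum over $L$, and let $K\to\infty$ and then $\varepsilon\to0$. $\square$

## 5. Proof of main results

We first show that a nonnegligible linear part produces a regular stationary solution. We use the notation of Section 3.1 with $\theta=0$.

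**Proposition 5.1.** *Let $f_n=\phi_n(F_n)$, with $\phi_n$ admissible and $\operatorname{Var}f_n\le1$. Suppose that, along some sequence of values of $n$,*
$$\mathrm E|\phi_n(F_n(-1,-z))-f_n|\to0\qquad\text{for every }z\in\mathcal R.\tag{5.1}$$
*If $V$ does not tend to $0$ along this sequence, then a regular stationary solution exists.*

*Proof.* Pass to a subsequence on which $V\ge c$.

*Step 1: the coefficients $m$ vary slowly.* Let $\Delta:=\phi_n(F_n(-1,-z))-f_n$. Translation invariance gives $m(a+(1,z))-m(a)=\mathrm E[\xi_a\Delta]$. Since $\|\sum w_a\xi_a\|_4\le C\|w\|_{\ell^2}$, duality gives
$$\|m(\cdot+(1,z))-m\|_{\ell^2}\le C\|\Delta\|_{4/3}\le C\|\Delta\|_1^{1/2}\|\Delta\|_2^{1/2}.$$
Here $\|\Delta\|_2\le2$. So by (5.1),
$$\delta_n:=\max_{z\in\mathcal R}\|m(\cdot+(1,z))-m\|_{\ell^2}\to0.\tag{5.2}$$
Because $m$ vanishes outside the times $1,\dots,n$, it follows that
$$\|m(1,\cdot)\|_{\ell^2}\le\delta_n,\qquad\|m(n-j,\cdot)\|_{\ell^2}\le(j+1)\delta_n.\tag{5.3}$$

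*Step 2: two measures.* For $t<n$, let $G_t(x):=F_{n-t}(t,x)$ and let $q_t(x,\cdot)$ be the maximizer in (S3). For $t\ge n$, let $G_t:=0$ and let $q_t(x,\cdot)$ be the point mass at $0$. Write $\omega_a\in\Omega$ for these data as seen from $a=(t,x)$. It depends only on the slices after time $t$, and its law depends only on $n-t$.

Define probability measures on $\Omega$ by
$$Q_n(U):=\frac1V\sum_am(a)^2\,\mathrm EU(\omega_a),\qquad\tilde Q_n(U):=\frac1{\tilde V}\sum_am(a)\,\mathrm E[Y_aU(\omega_a)],$$
where $\tilde V:=\sum_am(a)\mathrm EY_a$. By (3.5), $cV\le\tilde V\le CV$.

Let $U\ge0$ be bounded and measurable. The variables $\xi_aU(\omega_a)$ are centered and orthogonal. Indeed, of two distinct sites, the forcing at one with the smaller or equal time coordinate is independent of the other three factors. Therefore (3.5) gives
$$\tilde Q_n(U)\le\frac CV\,\mathrm E\Big[f_n\sum_am(a)\xi_aU(\omega_a)\Big]\le\frac C{\sqrt V}\,Q_n(U^2)^{1/2}.\tag{5.4}$$

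By Lemma 3.1, $Q_n(|G_t(x)|)\le C(t+|x|)$. So $\{Q_n\}$ is tight, and by (5.4) so is $\{\tilde Q_n\}$. Pass to weak limits $Q$ and $\tilde Q$. Then (5.4) shows that $\tilde Q=\rho Q$ for some $\rho\in L^2(Q)$.

*Step 3: the properties (S1)–(S4).* Each $Q_n$ is invariant under spatial shifts. By (5.2), a unit time shift changes it by $O(\delta_n)$ in total variation. Together with Fatou's lemma, this proves (S1).

Property (S2) holds for each $Q_n$ and passes to the limit. For fixed $(t,x)$, the condition in (S3) is closed. Its $Q_n$-probability tends to $1$, by (5.3). This proves (S3).

For (S4), let $U$ be bounded and continuous. Then so is
$$U^*(\omega):=\sum_zq_0(0,z)U(\Theta_{1,z}\omega).$$
The Markov property of the polymer gives
$$Y_{(t+1,y)}=\sum_zY_{(t,y-z)}\,q_t(y-z,z)\qquad\text{for }1\le t<n.$$
Substitute this in $\tilde Q_n(U)$, and recall that $m(n+1,\cdot)=0$. We obtain
$$\tilde V\,|\tilde Q_n(U)-\tilde Q_n(U^*)|\le C\|U\|_\infty\Big(\sum_xm(1,x)^2+\sum_{z\in\mathcal R}\sum_a|m(a+(1,z))-m(a)|\,m(a)\Big).$$
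By (5.2) and (5.3), the right side is at most $C\|U\|_\infty(\delta_n^2+\delta_n\sqrt V)$. Hence $\tilde Q(U)=\tilde Q(U^*)$, which is (S4). $\square$

When $d\ge2$, the following lemma takes the place of Lemma 3.3. Its first step is the classical localization estimate; see [12].

**Lemma 5.2.** *If $\tau=1$ and $\gamma(\theta)<\lambda(\theta)$, then $X_n:=F_n^\theta-n\gamma(\theta)$ is not tight.*

*Proof.* Suppose that it is tight, and drop $\theta$ from the notation. Write $F_{t+1}-F_t=\lambda+\ln W_t$. Here $W_t$ is an average of the variables $e^{\beta\xi_{t+1}(y)-\Lambda(\beta)}$, with weights that are determined by the past and are at most $\max\mu_t$.

Given the past, $W_t$ has mean $1$ and variance at most $C\max\mu_t$. By Jensen's inequality, $1/W_t$ has bounded second moment. Since $-\ln w\le(1-w)+(1-w)^2/w$,
$$-\mathrm E\ln W_t\le C\,\mathrm E(\max\mu_t)^{1/2}.$$
The Cesàro averages of the left side tend to $\lambda-\gamma>0$.

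Call $t$ *good* if $\max\mu_t\ge c$ and $X_t\ge-1/c$. The last estimate and tightness show that, if $c$ is small enough, then for all large $T$ there are at least $cT$ good times before $T$ with probability at least $c$.

Fix $b>0$. Choose $j$ with $j(\lambda-\gamma)\ge b+1/c-\ln c$. Since $\mathrm Ee^{F_j}=e^{j\lambda}$, we have $\mathrm P\{F_j\ge j\lambda\}>0$. Restart from the largest atom of $\mu_t$. Given the past, a good time $t$ is then followed by $X_{t+j}\ge b$ with at least this probability.

Make such attempts at successive good times that are at least $j$ apart. For large $T$, the first time $\varsigma$ with $X_\varsigma\ge b$ then satisfies $\mathrm P\{\varsigma\le2T\}\ge c/2$.

Choose $K$ with $\mathrm P\{X_n<-K\}\le\frac14$ for all $n$. Condition on the past at time $\varsigma=t\le2T$. By Markov's inequality, with probability at least $\frac12$, the sites $y$ with $F_{2T-t}(t,y)\ge(2T-t)\gamma-K$ carry at least half of $\mu_t$. Therefore
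$$\mathrm P\{X_{2T}\ge b-K-\ln2\}\ge c/4.$$
Since $b$ is arbitrary, this contradicts tightness. $\square$

### 5.1. Remaining proofs

*Proof of Theorems 2.2, 2.3 and 2.4.* In each of these settings, $F_n^\theta-n\gamma(\theta)$ is not tight for any $\theta$, by Lemma 3.3 or Lemma 5.2. So Proposition 4.3 and the discussion after Definition 3.5 show that no regular stationary solution exists. Proposition 5.1 and Lemma 3.2 then yield
$$\operatorname{Var}T_sf_n\to0\qquad\text{for every }s>0,\tag{5.5}$$
whenever $\phi_n$ is admissible, $\operatorname{Var}f_n\le1$ and (5.1) holds.

Lemma 3.1 gives $\mathrm E|F_n(-1,-z)-F_n|\le C$ for $z\in\mathcal R$. We use this bound twice.

First suppose that $\operatorname{Var}F_n\to\infty$. The functions $\phi_n(y):=y/(\operatorname{Var}F_n)^{1/2}$ then satisfy (5.1). Hence
$$\operatorname{Corr}(F_n,F_n')=\operatorname{Var}T_{s/2}f_n\to0,$$
which is (2.2).

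Next suppose that $\sup_b\mathrm P\{|F_n-b|\le1\}\to0$. Let $b_n$ be any sequence, and put $\phi_n(y):=1/(1+e^{b_n-y})$. Then
$$\mathrm E\phi_n'(F_n)\to0,\qquad\|f_n-\mathbf 1_{\{F_n>b_n\}}\|_2\to0.$$
For every $K>0$,
$$\mathrm E|\phi_n(F_n(-1,-z))-f_n|\le Ke^K\,\mathrm E\phi_n'(F_n)+C/K,$$
so (5.1) holds. By (5.5), $\operatorname{Var}T_s\mathbf 1_{\{F_n>b_n\}}\to0$. Since $b_n$ was arbitrary, the Cauchy–Schwarz inequality gives (2.3).

When $d=1$, Lemma 3.3 verifies both suppositions. This proves Theorems 2.2 and 2.3.

It remains to prove the converse in part 1 of Theorem 2.4. The variables $\xi_a$ are orthonormal eigenfunctions of the nonnegative operator $T_s$, with eigenvalue $e^{-s}$. So (3.5) gives
$$\operatorname{Cov}(F_n,F_n')\ge e^{-s}\sum_{z\in\mathcal R}(\mathrm E[\xi_1(z)F_n])^2\ge c.$$
Thus (2.2) forces $\operatorname{Var}F_n\to\infty$. $\square$

## 6. An example

Consider last-passage percolation, as in Theorem 2.3. Jensen's inequality does not bound the increments of $\mathrm EF_n$ in this case. We use instead an $L^1$ contraction of the kind studied by Crandall and Tartar [13]. The following lemma was used in Lemma 3.1, and it completes the proof of Theorem 2.3.

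**Lemma 6.1.** *In the setting of Theorem 2.3, $\sup_n(\mathrm EF_{n+1}-\mathrm EF_n)<\infty$.*

*Proof.* Let $g_0\equiv0$, and define
$$y_n:=g_n+\xi_n,\qquad g_{n+1}(x):=\max\{y_n(x),y_n(x+1)\}.$$
Then $g_n(x)$ has the law of $F_n$. Put $\eta_n(x):=y_n(x+1)-y_n(x)$, which has mean zero. Since $g_{n+1}=y_n+(\eta_n)_+$,
$$D_n:=\mathrm EF_{n+1}-\mathrm EF_n=\tfrac12\mathrm E|\eta_n(0)|,$$
and
$$\eta_{n+1}(x)=\eta_n(x+1)_+-\eta_n(x)_-+\xi_{n+1}(x+1)-\xi_{n+1}(x).$$

Let $\eta'$ solve the same recursion from time $k$ onward, with $\eta'_k(x):=\xi_k(x+1)-\xi_k(x)$. The pair $(\eta,\eta')$ is stationary in space, and
$$|a_+-b_+|+|a_--b_-|=|a-b|\qquad\text{for all }a,b\in\mathbf R.$$
Therefore $\mathrm E|\eta_j(0)-\eta'_j(0)|$ is nonincreasing for $j\ge k$.

Since $\eta'_{k+n}$ has the law of $\eta_n$, it follows that
$$D_n\le D_{k+n}+D_k+D_0.$$
Average over $k\le K$ and let $K\to\infty$. This gives $D_n\le2\lim_k\mathrm EF_k/k+D_0$, which is finite. $\square$
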